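\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\zo}{\{0,1\}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\rk}{\mathsf{rank}}
\newcommand{\Tr}{\mathsf{Tr}}
\newcommand{\IP}{\mathsf{IP}}
\newcommand{\Maj}{\mathsf{Maj}}
\newcommand{\DExt}{\mathsf{DExt}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Dec}{\mathsf{Dec}}

\title{Invertible Affine Extractors and Wiretap Protocols\\
for Polylogarithmic Entropy}
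\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An invertible affine extractor yields a wiretap protocol that is secure
against an intruder who observes linear combinations of the transmitted
symbols. We construct explicit, perfectly invertible affine extractors
over every fixed finite field $\F_q$. For an absolute constant $C$, they
handle every entropy $k\ge\log^C n$ and every error
$\eps\ge 2^{-k/\log^C n}$, and they output $k-2\log_q(1/\eps)-O(1)$
symbols, as many as a random function. Over the binary field, earlier
explicit affine extractors for polylogarithmic entropy had at best
polynomially small error, even for one output bit. We obtain wiretap
protocols with zero leakage that hide $n-t-2\log_q(1/\eps)-O(1)$ symbols
from $t$ adaptive linear observations, for every $t\le n-\log^C n$ and
$\eps\ge 2^{-(n-t)/\log^C n}$. Along the way we construct directional
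affine extractors for the same range of entropy and error.
\end{abstract}

\section{Introduction}

\IEEEPARstart{A}{lice} transmits $n$ symbols to Bob, and an intruder with
unlimited computing power inspects $t$ of them, at positions of his
choice. Alice and Bob share no key. They want Bob to recover a message of
$m$ symbols about which the intruder has learned almost nothing. This is
the wiretap~II problem of Ozarow and Wyner~\cite{OW}. The message can be
essentially no longer than $k:=n-t$, and the task is to approach this
bound with efficient algorithms over a small alphabet. If the symbols
pass through a linear channel code or network code, the intruder sees
linear combinations of them, and secrecy should survive this as well.

Cheraghchi, Didier and Shokrollahi~\cite{CDS} reduced the problem to the
construction of \emph{invertible affine extractors}. These are maps
$\F_q^n\to\F_q^m$ whose output is $\eps$-close to uniform on every affine
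subspace of dimension $k$, and whose preimages can be sampled
efficiently. Their main theorem treats $t=\delta n$ for a constant
$\delta<1$. It gives $m=k-o(n)$ and $\eps=O(2^{-n^\alpha})$ for any
$\alpha<1/3$.

Much has been learned about affine extractors over small fields since
then, mostly without regard to inversion. One line of work aims at small
error. Error $2^{-\Omega(n)}$ is known for $k=\Omega(n)$
\cite{Bou,Yeh,Li11}. In that range, over $\F_2$, Li~\cite{Li26} recently
obtained output length $k-2\log(1/\eps)-O(1)$, even for sumset sources.
Li and Zhong~\cite{LZ26} reach entropy $O(n/\log n)$ with error
$2^{-n^{1-\eta}}$, for any fixed $\eta>0$. For the related two-source
problem, \cite{Li26} also reports unpublished work of Doron and Goodman
with entropy $n^{1-\alpha}$ and error $2^{-k^\alpha}$, for some constant
$\alpha>0$.

A second line aims at small entropy. Li obtained polylogarithmic entropy
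with error $n^{-\Omega(1)}$ \cite{Li16}, and entropy $O(\log n)$ with
constant error~\cite{Li23}. These errors are not negligible. At such
entropies, small error has been achieved for the special case of
bit-fixing sources. Rao~\cite{Rao} extracts $(1-o(1))k$ bits from them
with error $2^{-k^{\Omega(1)}}$, and Doron and Fridman~\cite{DF} lower
the entropy requirement to $\tilde O(\log n)$. We know of no explicit
affine extractor over $\F_2$ with negligible error at entropy $n^{o(1)}$.

\subsection{Overview of our Results}

Our main result is Theorem~\ref{thm:main}. For an absolute constant $C$,
every fixed prime power $q$, and all integers $k\le n$ and
$1\le\Delta\le k/\log^C n$, it gives an explicit invertible affine
extractor for entropy $k$ with
\[
  m=k-\Delta \qquad\text{and}\qquad \eps=4q^{-\Delta/2}.
\]
The corresponding wiretap protocols are given in
Theorem~\ref{thm:wiretap}. They improve the main theorem of \cite{CDS} in
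three respects. The intruder may see all but polylogarithmically many
symbols. The error may be as small as $2^{-k/\mathrm{polylog}\,n}$. The
message is shorter than $n-t$ by only $2\log_q(1/\eps)+O(1)$ symbols.
Section~\ref{sec:further} extends the protocols to alphabets of any size.

The entropy loss $\Delta$ matches the probabilistic bound up to an
additive constant, and no affine extractor can improve it by more than a
factor of about two (Proposition~\ref{prop:lower}). The entropy
requirement is $\log(1/\eps)\cdot\mathrm{polylog}\,n$. Here we fall short
of a random function, which needs only $O(\log(n/\eps))$. In particular,
our theorem does not subsume the error $2^{-\Omega(n)}$ known at linear
entropy, or the entropy thresholds of \cite{Li23,DF}. We have not tried
to optimize $C$.

The construction has three steps.
\begin{enumerate}
\item We apply a linear seeded extractor with all of its polynomially many
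seeds, as in \cite{Li16}, and call the results \emph{rows}. Each row
hashes itself into a bin, and we select the rows in lightly loaded bins.
This is Feige's selection rule~\cite{Feige}, brought to extractors by
Li~\cite{Li13}. The main new ingredient is a family of hash functions for
which the selected rows are almost all jointly uniform, except with
probability exponentially small in their number
(Section~\ref{sec:select}).

\item The selected rows depend on the source, so they cannot simply be
output. However, the selection is approximated by polynomials of
polylogarithmic degree. We therefore apply to these rows a function that
is uncorrelated with all such polynomials (Section~\ref{sec:dir}). This
step rests on the recent exponential correlation bounds of Chattopadhyay,
Hatami, Lee, Lovett, Tal and Viola~\cite{CHLLTV}. The result is a
\emph{directional} affine extractor in the sense of \cite{GPT,LZ24}.

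\item We use its output as the seed of a linear extractor, following
\cite{GR,Sha}, and make the composition invertible by the masking device
of \cite{CDS}. The directional property lets us count collisions, which
gives the small entropy loss (Section~\ref{sec:main}).
\end{enumerate}

\section{Preliminaries and Basic Facts}

We fix a prime $p$ and write $\F:=\F_p$ and $\omega:=\exp(2\pi i/p)$.
Logarithms are binary unless a base is shown, and $[n]:=\{1,\dots,n\}$.
Implied constants may depend on $p$, and $n$ is always sufficiently large
in terms of $p$. A term $o(1)$ tends to zero with $n$, uniformly in the
sources and vectors under discussion. \emph{Explicit} means computable in
deterministic polynomial time. The extension fields and irreducible
polynomials that we use are explicit by \cite{Shoup}. We write $\Tr$ for
the trace to $\F$.

An \emph{affine source} is a random variable that is uniform on a coset
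of a linear subspace $V$. We call $V$ its \emph{direction} and $\dim V$
its \emph{dimension}, or entropy. Conditioning on the values of $c$
linear forms leaves an affine source and lowers the dimension by at most
$c$. A linear map is \emph{surjective on $V$} if it maps $V$ onto its
whole codomain. Such a map sends the source to the uniform distribution.

We use two standard facts. First, if $Q$ is a polynomial of degree at
most two whose polar form $Q(x+y)-Q(x)-Q(y)+Q(0)$ has rank $\rho$, then
$|\Exp\,\omega^{Q}|\le p^{-\rho/2}$. Restricting to an affine subspace of
codimension $c$ lowers this rank by at most $2c$.

Second, a \emph{$\beta$-biased} vector $z\in\F^n$, that is, one with
$|\Exp\,\omega^{c\cdot z}|\le\beta$ for all $c\ne0$, can be generated
explicitly from $O(\log(n/\beta))$ uniform symbols~\cite{AGHP}. For
instance, take $z_i:=\Tr(ab^{i-1})$ with $a,b$ uniform in an extension
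field of size at least $n/\beta$. Fourier expansion gives
\begin{equation}\label{eq:bias}
  \Pr[z\in A]\le p^{-c}+\beta
  \quad\text{for every affine subspace $A$ of codimension $c$.}
\end{equation}

\section{The Formal Model}

We use the definitions of \cite{CDS} in the case of perfect inversion and
zero leakage. The encoder's randomness consists of uniform symbols of the
alphabet. Since the rate may tend to zero, running times are measured in
the block length.

\begin{defn}
A map $f\colon\F_q^n\to\F_q^m$ is a \emph{$(k,\eps)$ affine extractor} if
$f(X)$ is within statistical distance $\eps$ of uniform for every affine
source $X$ over $\F_q$ of dimension at least $k$. It is \emph{invertible}
if there is an explicit bijection
$A\colon\F_q^m\times\F_q^{n-m}\to\F_q^n$ with $f(A(x,z))=x$ for all
$x,z$.
\end{defn}

It suffices to check sources of dimension exactly $k$, because larger
ones are mixtures of these.

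\begin{defn}
A \emph{$(t,\eps,0)$-resilient wiretap protocol} over an alphabet
$\Sigma$ consists of an efficient randomized encoder
$\Enc\colon\Sigma^m\to\Sigma^n$ and an efficient decoder $\Dec$ such
that:
\begin{enumerate}
\item[(a)] $\Dec(\Enc(x))=x$ always holds;
\item[(b)] if the message is uniform, then its distribution conditioned
on any possible values of any $t$ symbols of its encoding is within
statistical distance $\eps$ of uniform.
\end{enumerate}
\end{defn}

\section{Linear Seeded Extractors for Affine Sources}

We need two families of linear maps, one with a long output and one with
a short seed. Both start from the lossless condenser of Guruswami, Umans
and Vadhan~\cite{GUV}, in the linear form observed in \cite{Che}.

\begin{lem}\label{lem:cond}
For $1\le k\le n$ and integers $a,b\ge1$, there are explicit linear maps
$\Gamma_y\colon\F^n\to\F^{\lceil k/a\rceil(a+b)}$, $y\in\F^{a+b}$, such
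that on every subspace $V$ of dimension at most $k$, all but a
$2n^2p^{-b}$ fraction of them are injective.
\end{lem}

\begin{proof}
Let $E$ be irreducible of degree $n$ over $\F_Q$. For a polynomial $f$ of
degree less than $n$ and $y\in\F_Q$, put
$\Gamma_y(f):=((f^{h^i}\bmod E)(y))_{0\le i<\mu}$. The expansion theorem
of \cite{GUV} states that every set $V$ of at most $h^\mu$ such
polynomials satisfies
\[
 \sum_{y}|\Gamma_y(V)|\ge\bigl(Q-(n-1)(h-1)\mu\bigr)|V|.
\]
Take $Q=p^{a+b}$, $h=p^a$ and $\mu=\lceil k/a\rceil$, and read
$x\in\F^n$ as a list of coefficients. Each $\Gamma_y$ is then
$\F$-linear. If it is not injective on the subspace $V$, then
$|\Gamma_y(V)|\le|V|/2$. So this happens for at most a
$2nh\mu/Q\le2n^2p^{-b}$ fraction of the $y$.
\end{proof}

\begin{lem}\label{lem:long}
Let $1\le\Delta<k\le n$ and $b:=\Delta+\lceil2\log n\rceil$. There are
explicit surjective linear maps $T_y\colon\F^n\to\F^{k-\Delta}$, with a
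seed $y$ of $O(\sqrt{kb}+b)$ symbols, such that on every subspace of
dimension at least $k$, all but a $4p^{-\Delta}$ fraction of them are
surjective.
\end{lem}

\begin{proof}
Use Lemma~\ref{lem:cond} with $a=\lceil\sqrt{kb}\rceil$. Its output
length is $k+\delta$ with $0\le\delta\le2a+b$. Follow it by the matrix
$(I\mid A)$, where $A$ is an independent $p^{-\delta-\Delta}$-biased
matrix of size $(k-\Delta)\times(\delta+\Delta)$.

Let $\dim V=k$. Except with probability $2p^{-\Delta}$, the condensed
space $V_1$ has codimension $\delta$. If $(I\mid A)$ is not surjective on
$V_1$, then $cA=c'$ for some $(c,c')\in V_1^\perp$ with $c\ne0$. By
\eqref{eq:bias}, this has probability at most
$p^\delta\cdot2p^{-\delta-\Delta}$. Finally, replace each map that is not
surjective on $\F^n$ by a coordinate projection.
\end{proof}

The second family uses the designs of Nisan and Wigderson in the manner
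of Trevisan~\cite{NW,Tre}. Over $\F_2$, linear extractors with
logarithmic seed at this entropy were given in \cite{Li16}. We view
$\F^\ell$ as a list of $\ell/g$ \emph{words} of $g$ symbols each.

\begin{lem}\label{lem:short}
Let $K=p^g$, let $\ell$ be a multiple of $g$, and suppose that both lie
between $\log n$ and a fixed power of $\log n$. There are explicit linear
maps $L_1,\dots,L_N\colon\F^n\to\F^\ell$, where $N$ is a power of $p$ and
$n^3\le N\le n^4$, with the following properties.
\begin{enumerate}
\item[(a)] If $\dim V\ge\ell^3$, then $L_j$ is surjective on $V$ for all
but $o(N)$ indices $j$.
\item[(b)] If $v\ne0$ and $i\le\ell/g$, then the $i$th word of $L_jv$ is
nonzero for all but $o(N)$ indices $j$.
\end{enumerate}
\end{lem}

\begin{proof}
Use Lemma~\ref{lem:cond} with $k=\ell^3$, $a=1$ and
$b=\lceil3\log_pn\rceil$. This gives between $n^3$ and $p^2n^3$ maps
$\Gamma_y$, with polylogarithmic output length $n_1$ and failure
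probability at most $2/n$. Let $A(\cdot)$ generate a $\beta$-biased
$g\times n_1$ matrix, $\beta:=1/(K\ell^2)$, from $e=O(\log\log n)$
symbols.

Choose sets $S_1,\dots,S_{\ell/g}\subseteq[pe^2]$ of size $e$ whose
pairwise intersections have size at most $\log_p\ell$. One may take the
graphs, on $e$ points, of distinct polynomials of degree at most
$\log_p\ell$ over an extension of $\F$ of size between $e$ and $pe$. For
$j=(y,z)$ with $z\in\F^{pe^2}$, let the $i$th word of $L_jx$ be
$A(z|_{S_i})\Gamma_yx$. There are $n^{o(1)}$ choices of $z$, so $N$ is as
claimed.

The probability of a zero word in (b) is at most $2/n+1/K+\beta=o(1)$.
For (a), assume that $\dim V=\ell^3$ and fix $y$ such that
$V_1:=\Gamma_y(V)$ has the same dimension. If $L_j$ is not surjective on
$V$, then for some $i$ and some nonzero $c\in\F^g$, the form
$cA(z|_{S_i})$ on $V_1$ lies in the span of the rows of the other
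matrices $A(z|_{S_{i'}})$. Fix $i$, $c$, and the symbols of $z$ outside
$S_i$. Each other matrix now has at most $\ell$ possible values, and all
their rows together span a space of dimension at most $\ell^2$. By
\eqref{eq:bias} and a union bound over $i$ and $c$, the failure
probability is at most $\ell K(p^{\ell^2-\ell^3}+\beta)=o(1)$.
\end{proof}

\section{Selecting Independent Rows without a Seed}\label{sec:select}

Most rows $L_jX$ of an affine source are uniform, but there are far more
rows than the source has entropy. The rows may therefore be tied together
by many unknown linear relations. To defeat these relations, we give each
row its own \emph{profile} of block lengths.

\subsection{Preliminaries on Profiles}

Let $\Omega$ be a set of size $K\ge3$. A \emph{profile} of weight $W$ is
a function $w\colon\Omega\to\{1,2,\dots\}$ whose values sum to $W$. Two
profiles are \emph{equivalent} if they differ by a permutation of
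$\Omega$. A list of profiles $w_1,\dots,w_m$ defines a weighted agreement
\[
  \kappa(a,b):=\sum_{i:\,a_i=b_i}w_i(a_i),\qquad a,b\in\Omega^m .
\]
The next lemma says that approximate knowledge of $\kappa$, even on an
exponentially small set, determines most of the profiles. It is proved in
Appendix~\ref{app:rigid}.

\begin{lem}\label{lem:rigid}
There is an absolute constant $C_0\ge1$ with the following property. Let
$w_1,\dots,w_m$ and $w'_1,\dots,w'_m$ be profiles of weight $W$, with
agreements $\kappa$ and $\kappa'$. Let $\eta>0$, let
$\cB\subseteq\Omega^m$ have density at least $\exp(-\eta m)$, and let
$F\colon\cB\to\Omega^m$ satisfy
\[
  |\kappa(a,b)-\kappa'(F(a),F(b))|\le\eta m\qquad(a,b\in\cB).
\]
Then for all but $C_0W^4\eta^{1/4}m$ indices $i$, the profile $w_i$ is
equivalent to some $w'_{i'}$.
\end{lem}

From now on, $K=p^g$ is the least power of $p$ that is at least
$5\log n$, and $\Omega:=\F^g$, $W:=4K^2$. For $j\in[n^4]$, let
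$j_1,\dots,j_\nu$ be the binary digits of $j-1$, where
$\nu:=\lceil4\log n\rceil$. Let $w_j$ take the values $2i+j_i$ for
$i\in[\nu]$, then $K-\nu-1$ values equal to $1$, and one last value that
makes the sum $W$. The last value exceeds $2K^2$, so the multiset of
values determines $j$. Hence the profiles $w_j$ are pairwise
inequivalent.

\subsection{The Construction}

Set
\begin{gather*}
 \theta:=\frac1{\log^2n},\qquad \gamma:=\frac{\theta}{8W},\qquad
 \eta:=\Bigl(\frac{\gamma}{2C_0W^4}\Bigr)^4,\qquad
 R:=\Bigl\lceil\frac{10g}\eta\Bigr\rceil,\qquad
 M:=\Bigl\lceil\frac{20\log n}\eta\Bigr\rceil,\\
 \ell_1:=Mg+(2RWM+1)\nu,\qquad
 d:=\ell_1\lceil\log n\rceil^{13},\qquad
 \ell_2:=4d^2\lceil\log n\rceil^2 .
\end{gather*}
Let $\ell$ be the least multiple of $g$ that is at least $\ell_1+\ell_2$.
It is bounded by an absolute power of $\log n$. Take $L_1,\dots,L_N$ from
Lemma~\ref{lem:short}. Let $u_0$ be the least power of $p$ that is at
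least $\log^2n$. The one free parameter is a power $u$ of $p$ with
$u_0\le u\le n$. Put
\[
  P:=N/u,\qquad r:=2u .
\]

We read the following items from disjoint coordinates of the row $L_jx$:
\begin{itemize}
\item for each \emph{cell} $i\in[M]$, an \emph{address}
$a_{j,i}(x)\in\Omega$, namely the $i$th word;
\item for each $i\in[M]$ and $\alpha\in\Omega$, a \emph{block}
$U_{j,i,\alpha}(x)\in\F_P^{2Rw_j(\alpha)}$;
\item a \emph{mask} $\mu_j(x)\in\F_P$;
\item a \emph{payload} $Z_j(x)\in\F^{\ell_2}$.
\end{itemize}
The first three items occupy at most $\ell_1$ coordinates. Let $\IP$
denote the inner product over $\F_P$ of the two halves of a vector. The
\emph{bin} of row $j$ is
\[
  h_j(x):=\mu_j(x)+\sum_{i\in[M]}\IP\bigl(U_{j,i,a_{j,i}(x)}(x)\bigr)
  \in\F_P .
\]
Because of the mask, $h_j(X)$ is exactly uniform whenever $L_jX$ is.

Split $[N]$ into $u/u_0$ intervals of length $Pu_0$. In each interval,
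take the first element of $\F_P$, in a fixed order, that is the bin of at
most $u_0$ rows of the interval. Such an element exists by averaging.
Select the rows of the interval that lie in this bin. Let
$J(x)\subseteq[N]$ be the set of all selected indices, so that
$|J(x)|\le u$.

\subsection{The Analysis}

We study the selections at $x$ and $x+v$ together, for a fixed nonzero
$v\in\F^n$. Let $X$ be an affine source with direction $V$. Call $j$
\emph{sensitive} if $a_{j,i}(v)\ne0$ for at least half of the cells $i$.
By Lemma~\ref{lem:short}(b) and Markov's inequality, all but $o(N)$
indices are sensitive.

A pair $(j,\sigma)\in[N]\times\zo$ stands for row $j$ evaluated at
$x+\sigma v$. A set $\cS$ of pairs is \emph{independent} if its indices
$j$ are distinct and the concatenation $L_\cS$ of their maps $L_j$ is
surjective on $V$.

\begin{lem}\label{lem:orth}
Let $\cS,\cS'$ be independent sets of size $r$, all of whose indices are
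sensitive, and suppose that $|\cS\setminus\cS'|\ge\theta r$. For any
nonzero coefficients $c_j,c'_j\in\F_P$, the function
\[
 \psi(x):=\sum_{(j,\sigma)\in\cS}\Tr\bigl(c_jh_j(x+\sigma v)\bigr)
   -\sum_{(j,\sigma)\in\cS'}\Tr\bigl(c'_jh_j(x+\sigma v)\bigr)
\]
satisfies $|\Exp\,\omega^{\psi(X)}|\le N^{-4r}$.
\end{lem}

\begin{proof}
Each sum involves $m:=rM$ cells. Let $a,a'\in\Omega^m$ list the addresses
used by the first and the second sum. Each of these two lists is
uniformly distributed. Once they are fixed, the two sums become quadratic
polynomials. Let $B_a$ and $B'_{a'}$ be the polar forms of these
polynomials on $V$, viewed as linear maps $V\to V^*$, and let $H_a$ and
$H'_{a'}$ be their images.

Put $D:=2R\log_pP$. For $c\ne0$, the polar form of $\Tr(c\,\IP(\cdot))$
is nondegenerate over $\F$. Since $\cS$ is independent, the
$\F$-coordinates of all its blocks are linearly independent on $V$. Hence
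$H_a$ is the direct sum of the coordinate spans of the blocks addressed
by $a$, and the block $U_{j,i,\alpha}$ contributes dimension
$Dw_j(\alpha)$. The same holds for $\cS'$. Give each cell the profile of
its row. For all $a,b,a',b'\in\Omega^m$ we get
\begin{equation}\label{eq:dim}
 \dim(H_a\cap H_b)=D\kappa(a,b),\qquad
 \dim(H'_{a'}\cap H'_{b'})=D\kappa'(a',b').
\end{equation}

Let $\rho:=\eta mD/4\ge5gm$. We claim that $\rk(B_a-B'_{a'})>\rho$ except
with probability $\exp(-\eta m)$. Let $S,S'\subseteq[N]$ be the index
sets of $\cS,\cS'$.

\emph{Case 1: $|S\setminus S'|\ge\gamma r$.} Let $\cB$ be the set of all
$a$ for which some $a'$ gives rank at most $\rho$, and let $F(a)$ be such
an $a'$. For $a\in\cB$, each of $H_a$ and $H'_{F(a)}$ is contained in the
sum of the other and a space of dimension at most $\rho$. So their
dimensions differ by at most $\rho$. Likewise, for $a,b\in\cB$, the
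dimensions of $H_a+H_b$ and $H'_{F(a)}+H'_{F(b)}$ differ by at most
$2\rho$. By \eqref{eq:dim},
\[
 |\kappa(a,b)-\kappa'(F(a),F(b))|\le4\rho/D=\eta m .
\]
Suppose that $\cB$ had density at least $\exp(-\eta m)$. By
Lemma~\ref{lem:rigid}, all but $\gamma m/2$ cells of $\cS$ would have a
profile equivalent to that of a cell of $\cS'$. But the rows in
$S\setminus S'$ have at least $\gamma m$ cells, and none of these has
such a profile. So $\cB$ has smaller density, as claimed.

\emph{Case 2: $|S\setminus S'|<\gamma r$.} At least $\theta r/2$ indices
then occur in both sets with different values of $\sigma$. They are
sensitive, so for every $x$ there are at least $\theta m/4$ cells in
which the two sums address different blocks. The part of $B_a-B'_{a'}$
that comes from $S\cap S'$ is a direct sum over blocks, and each of these
cells adds at least $2D$ to its rank. The rows outside $S\cap S'$ have at
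most $2\gamma m$ cells, each of rank at most $WD$. So the total rank is
always at least $\theta mD/2-2\gamma mWD=\theta mD/4>\rho$. This proves
the claim.

Conditioning on $(a,a')$ fixes at most $2gm$ linear forms. If the rank on
$V$ exceeds $\rho$, then $\psi$ is a quadratic polynomial of polar rank
at least $\rho-4gm\ge m$ on the conditioned source. Therefore
\[
 |\Exp\,\omega^{\psi(X)}|\le\exp(-\eta m)+p^{-m/2}
 \le2\exp(-20r\log n)\le N^{-4r}. \qedhere
\]
\end{proof}

Now fix arbitrary \emph{targets} $b_{j,\sigma}\in\F_P$, and define the
set of \emph{hits}
\[
 \cH(x):=\{(j,\sigma):h_j(x+\sigma v)=b_{j,\sigma}\}.
\]
If all $2N$ bins were uniform and independent, there would be no hit with
probability about $\exp(-2N/P)=\exp(-r)$. We show that the same exponent
holds for an affine source.

\begin{lem}\label{lem:nohit}
Suppose that $\dim V\ge r\ell+\ell^3$. The probability that $\cH(X)$
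contains no pair $(j,\sigma)$ with $L_j$ surjective on $V$ is at most
$\exp(-r+o(r))$.
\end{lem}

\begin{proof}
Build a random independent set $\cS$ of size $r$, one pair at a time.
Choose each pair uniformly among those $(j,\sigma)$ for which $j$ is
sensitive and $L_j$ is surjective on the common kernel in $V$ of the maps
already chosen. By Lemma~\ref{lem:short}, there are at least
$(1-o(1))2N$ choices at each step. So every particular set is obtained
with probability at most $r!\,(2N)^{-r}\exp(o(r))$. Define
\[
 \phi_{j,\sigma}(x):=1-P\cdot\one[(j,\sigma)\in\cH(x)]
 =-\sum_{c\in\F_P\setminus\{0\}}
   \omega^{\Tr(c(h_j(x+\sigma v)-b_{j,\sigma}))},
\]
and let $\phi_\cS:=\prod_{(j,\sigma)\in\cS}\phi_{j,\sigma}$. On the event
in the statement, $\phi_\cS(X)=1$ for every independent $\cS$. The
probability of the event is therefore at most
\[
 \Exp_X\bigl(\Exp_\cS\,\phi_\cS(X)\bigr)^2
 =\Exp_{\cS,\cS'}\,\Exp_X\,\phi_\cS(X)\phi_{\cS'}(X),
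\]
where $\cS$ and $\cS'$ are sampled independently.

If $|\cS\setminus\cS'|\ge\theta r$, we expand the product and apply
Lemma~\ref{lem:orth} to each term. The inner expectation is at most
$P^{2r}N^{-4r}\le N^{-2r}$. For the other pairs we use Cauchy--Schwarz
and $\Exp\,\phi_\cS(X)^2=(P-1)^r$. Given $\cS$, at most
$(2N+1)^{2\theta r}=\exp(o(r))$ sets $\cS'$ of size $r$ satisfy
$|\cS\setminus\cS'|<\theta r$. Since $2N/P=r$, the total is at most
\[
 N^{-2r}+P^r\,r!\,(2N)^{-r}\exp(o(r))
 =N^{-2r}+\frac{r!}{r^r}\exp(o(r))=\exp(-r+o(r)). \qedhere
\]
\end{proof}

The sharp exponent lets us pass from one hit to almost $r$ independent
hits. For $J\subseteq[N]$ with $|J|\le u$, let $Z_J(x)\in\F^{u\ell_2}$
list the payloads $Z_j(x)$, $j\in J$, in order, padded with zeros. Call a
pair $(J,J')$ \emph{good} if the linear map $(Z_J,Z_{J'})$ has rank at
least $1.98\,u\ell_2$ on $V$.

\begin{lem}\label{lem:good}
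If $\dim V\ge4u\ell+\ell^3$, then $(J(X),J(X+v))$ is good except with
probability $\exp(-\Omega(u))$.
\end{lem}

\begin{proof}
First fix the targets. A given independent set $\cS$ with
$|\cS|\le0.99r$ is contained in $\cH(X)$ with probability $P^{-|\cS|}$,
and this event depends only on $L_\cS X$. Conditioned on $L_\cS X$, the
source is affine with direction $V':=V\cap\ker L_\cS$, and
$\dim V'\ge r\ell+\ell^3$. If $\cS$ is a maximal independent subset of
$\cH(X)$, then no hit has its map surjective on $V'$. By
Lemma~\ref{lem:nohit}, this has conditional probability at most
$\exp(-r+o(r))$. So the probability that $\cH(X)$ has no independent
subset larger than $0.99r$ is at most
\[
 \sum_{i\le0.99r}\binom{2N}{i}P^{-i}\exp(-r+o(r))
 \le\exp(o(r))\sum_{i\le0.99r}\frac{r^i\exp(-r)}{i!}
 =\exp(-\Omega(r)).
\]
The last step is the Chernoff bound for a Poisson variable of mean $r$.

Now take a union bound over all targets that depend only on $\sigma$ and
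on the interval containing $j$. There are $P^{2u/u_0}=\exp(o(u))$ of
them. For every $x$, one of these choices gives
\[
 \cH(x)=\bigl(J(x)\times\{0\}\bigr)\cup\bigl(J(x+v)\times\{1\}\bigr).
\]
An independent subset of this set of size at least $0.99r=1.98u$ shows
that the pair is good.
\end{proof}

\section{Directional Affine Extractors}\label{sec:dir}

\subsection{A Function Uncorrelated with Polynomials}

Identify $\F$ with $\{0,\dots,p-1\}$. For even $\lambda$ and
$x\in\F^\lambda$, let $\Maj(x)$ be $1$ if the integer sum of the
coordinates exceeds $(p-1)\lambda/2$, and $0$ otherwise.

\begin{lem}\label{lem:corr}
For every $d\ge1$ there is an even $\lambda=O(d^2)$ with the following
property. Let $x_1,\dots,x_b$ be independent and uniform in $\F^\lambda$,
let $c_1,\dots,c_b\in\F$ be nonzero, and let $Q$ be a polynomial over
$\F$ of degree at most $d$. Then
\[
 \bigl|\Exp\,\omega^{\sum_ic_i\Maj(x_i)+Q(x_1,\dots,x_b)}\bigr|
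 \le(1-4^{-p})^{\lfloor b/(p-1)\rfloor}.
\]
\end{lem}

For $p=2$ this is a weak form of the theorem of \cite{CHLLTV}, to which
the credit belongs. That theorem is stated for Boolean-valued polynomials
on the Boolean cube, so we prove the version above in
Appendix~\ref{app:corr}. We need it for inputs that are not fully
uniform.

\begin{lem}\label{lem:hard}
Let $n'$ be a multiple of $4$ that exceeds $ud^2$ by a sufficiently large
constant factor. There is an explicit $G\colon\F^{n'}\to\F^u$ with the
following property. If $X$ is an affine source, $Z$ is an affine map such
that $Z(X)$ has dimension at least $0.9n'$, the vector $c\in\F^u$ is
nonzero, and $\deg Q\le d$, then
\[
 \bigl|\Exp\,\omega^{c\cdot G(Z(X))+Q(X)}\bigr|
 \le2\exp(-\Omega(n'/d^2)).
\]
\end{lem}

\begin{proof}
Read the input as two elements $z_1,z_2$ of the field of size
$p^{n'/2}$. Let $z_3$ consist of the first $n'/4$ coordinates of
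$z_1z_2$. Cut $z_3$ into $\lfloor n'/(4\lambda)\rfloor$ pieces of length
$\lambda$ and apply $\Maj$ to each. Multiply the resulting column vector
by a generator matrix of an explicit linear code of dimension $u$ and
constant relative distance~\cite{Jus}. This defines $G$. Every nonzero
combination $c\cdot G$ involves $\Omega(n'/d^2)$ of the majorities.

Let $(z_1,z_2)=Z(X)$. Then $z_1$ is uniform on an affine subspace of
codimension $\delta_1$. Given $z_1$, the element $z_2$ is uniform on a
coset of a fixed subspace $U$ of codimension $\delta_2$, and
$\delta_1+\delta_2\le0.1n'$. If $z_2\mapsto z_3$ is not surjective on
$U$, then $\beta z_1$ is orthogonal to $U$ under the trace form for one
of fewer than $p^{n'/4}$ fixed nonzero elements $\beta$. This holds for
at most $p^{n'/4+\delta_2}$ of the $p^{n'/2-\delta_1}$ values of $z_1$,
hence with probability at most $p^{-0.15n'}$.

For every other value of $z_1$, the conditioned source can be
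parametrized affinely by $z_3$ and some further coordinates. Fix
everything except the pieces of $z_3$ that occur in $c\cdot G$. The
degree of $Q$ does not increase, and Lemma~\ref{lem:corr} applies.
\end{proof}

\subsection{The Construction and Analysis}

\begin{thm}\label{thm:dir}
There is an absolute constant $C_1$ such that for every $s\ge1$ with
$s\log^{C_1}n\le n$, there is an explicit map $\DExt\colon\F^n\to\F^s$
with the following property. For every affine source $X$ of dimension at
least $s\log^{C_1}n$, every nonzero $v\in\F^n$, and all $y,y'\in\F^s$,
\begin{equation}\label{eq:dir}
 \bigl|\Pr[\DExt(X)=y,\ \DExt(X+v)=y']-p^{-2s}\bigr|\le p^{-3s}.
\end{equation}
\end{thm}

\begin{proof}
Use Section~\ref{sec:select} with $u$ the least power of $p$ that is at
least $su_0$. For a suitable $C_1$ we have
$4u\ell+\ell^3\le s\log^{C_1}n$. Take $G$ from Lemma~\ref{lem:hard} with
$n'=u\ell_2$. Let $\DExt(x)$ be the first $s$ symbols of
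\[
 E(x):=G\bigl(Z_{J(x)}(x)\bigr).
\]
We show that for every nonzero $(c,c')\in\F^u\times\F^u$,
\begin{equation}\label{eq:fourier}
 \bigl|\Exp\,\omega^{c\cdot E(X)+c'\cdot E(X+v)}\bigr|
 \le\exp(-\Omega(u)).
\end{equation}
Since $u\ge s\log^2n$, Fourier inversion then gives \eqref{eq:dir}.

Fix a good pair $(J,J')$ and put
$\psi(x):=c\cdot G(Z_J(x))+c'\cdot G(Z_{J'}(x+v))$. Suppose that $c\ne0$;
the case $c'\ne0$ is symmetric. Conditioning on $Z_{J'}(X)$ makes the
second term constant, and leaves $Z_J(X)$ with dimension at least
$0.98n'$. By Lemma~\ref{lem:hard},
\begin{equation}\label{eq:uncorr}
 |\Exp\,\omega^{\psi(X)+Q(X)}|\le\exp(-\Omega(u\log^2n))
 \qquad\text{whenever }\deg Q\le d .
\end{equation}

Let $\chi(x)$ be the indicator of the event that $J(x)=J$ and
$J(x+v)=J'$. We approximate $\chi$ by the method of Razborov and
Smolensky~\cite{Raz,Smo}. Each bit $\one[h_j(x+\sigma v)=b]$ depends on
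at most $\ell_1$ linear forms, so it has degree $O(\ell_1)$. From these
bits, $\chi$ is computed by a circuit of polynomial size with four
layers, not counting negations:
\begin{enumerate}
\item test whether a bin has at most $u_0$ rows of an interval;
\item test whether row $j$ lies in bin $b$ and $b$ is the first such bin
for its interval;
\item take the OR over $b$, which tells whether $j$ is selected;
\item compare the selected sets with $J$ and $J'$ by one AND.
\end{enumerate}
Up to negations, each gate tests whether its input vector $z$ has Hamming
weight at most $\tau$, for some $\tau\le u_0$.

For each gate choose a uniform matrix $A$ over $\F$ with $O(u_0\log n)$
rows. Replace the gate by the test whether $Az=Az'$ for some Boolean
vector $z'$ of weight at most $\tau$. There are $n^{O(u_0)}$ such
vectors, so on any fixed input the error probability can be made smaller
than any fixed inverse power of $n$. The new gate depends only on $Az$
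and thus has degree $O(\log^3n)$. We obtain a random Boolean-valued
polynomial of degree $O(\ell_1\log^{12}n)\le d$ that equals $\chi(x)$
with probability at least $0.99$, for each $x$.

Take $t:=9u\lceil\log n\rceil$ independent copies $Q_1,\dots,Q_t$. Their
majority $\tilde\chi$ errs at each $x$ with probability at most
$2^t(0.01)^{t/2}\le2^{-t}$. Fix the copies so that
$\Pr[\tilde\chi(X)\ne\chi(X)]\le2^{-t}$. By Fourier expansion on $\F^t$,
the function $\tilde\chi$ is a combination of $p^t$ functions
$\omega^{Q}$ with coefficients of modulus at most one, where each $Q$ is
a linear combination of $Q_1,\dots,Q_t$. So \eqref{eq:uncorr} gives
\[
 |\Exp\,\chi(X)\omega^{\psi(X)}|
 \le2^{-t}+p^t\exp(-\Omega(u\log^2n))\le2^{1-t}.
\]
There are at most $(N+1)^{2u}$ good pairs, and $N\le n^4$. Together they
contribute at most $2^{-u}$ to \eqref{eq:fourier}. The remaining pairs
contribute $\exp(-\Omega(u))$ by Lemma~\ref{lem:good}.
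\end{proof}

\section{Invertible Affine Extractors and Wiretap Protocols}
\label{sec:main}

The usual analysis of a recycled seed \cite{GR,Sha} requires the seedless
extractor to work on what is left of the source after the long output has
been fixed. We will leave too little entropy for that. Instead we count
collisions, as in the leftover hash lemma~\cite{ILL}, and we include the
seed in the output. At constant entropy rate over $\F_2$, the resulting
output length was already attained in \cite{Li26}.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that the following holds for every
prime power $q$ and every $n$ that is sufficiently large in terms of $q$.
For all integers $k\le n$ and $1\le\Delta\le k/\log^Cn$, there is an
explicit invertible $(k,4q^{-\Delta/2})$ affine extractor
$f\colon\F_q^n\to\F_q^{k-\Delta}$.
\end{thm}

\begin{proof}
If $q=p^a$, an affine source over $\F_q$ is an affine source over $\F$ of
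$a$ times the length and dimension. After multiplying $n,k,\Delta$ by $a$
and increasing $C$ by one, we may therefore assume that $q=p$.

Put $m:=k-\Delta$. Let $s$ be a sufficiently large constant times
$\sqrt{k\Delta\log n}$, rounded up. For $C\ge2C_1+3$ we have
$\Delta\le s<m$ and $k-s\ge s\log^{C_1}n$. Take
$\DExt\colon\F^{n-s}\to\F^s$ from Theorem~\ref{thm:dir}. Take
$T_y\colon\F^{n-s}\to\F^{m-s}$ from Lemma~\ref{lem:long} for dimension
$k-s$, padding its seed to $s$ symbols. For
$x=(x_1,x_2)\in\F^s\times\F^{n-s}$, define
\[
  y(x):=x_1+\DExt(x_2),\qquad f(x):=\bigl(y(x),\,T_{y(x)}x_2\bigr).
\]

\emph{Inversion.} Given an output $(y,z)$, use $n-m$ further symbols to
specify a solution $x_2$ of the full-rank system $T_yx_2=z$. Then set
$x_1:=y-\DExt(x_2)$. This is an explicit bijection onto $\F^n$, and
$f(x_1,x_2)=(y,z)$.

\emph{Extraction.} Let $X=(X_1,X_2)$ be an affine source with direction
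$V$ of dimension $k$. Given $X_1$, the source $X_2$ is affine of
dimension at least $k-s$. So for every $v=(v_1,v_2)$ with $v_2\ne0$ and
every $y$, \eqref{eq:dir} gives
\begin{equation}\label{eq:seed}
 \Pr[y(X)=y(X+v)=y]\le p^{-2s}(1+p^{-s}),\qquad
 \Pr[y(X)=y]\ge p^{-s}(1-p^{-s}).
\end{equation}
If $v_2=0$ and $v_1\ne0$, then $y(X)\ne y(X+v)$ always.

Call $y$ \emph{useful} if $v\mapsto T_yv_2$ is surjective on $V$. The
projection of $V$ to the second part has dimension at least $k-s$, so the
fraction $\beta$ of useful seeds is at least $1-4p^{-\Delta}$. Let
$\cG\subseteq\F^m$ be the set of outputs with a useful seed, so that
$|\cG|=\beta p^m$. Let $\pi$ be the distribution of $f(X)$.

For $v$ uniform in $V$, the point $X+v$ is an independent copy of $X$. A
collision with seed $y$ requires $T_yv_2=0$. For a useful $y$, exactly
$p^{k-m+s}$ vectors $v\in V$ satisfy this equation. Treating $v=0$
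separately and using \eqref{eq:seed}, we get
\[
 \sum_{z\in\cG}\pi(z)^2
 \le p^{-k}\bigl(1+\beta p^s\cdot p^{k-m+s}\cdot p^{-2s}(1+p^{-s})\bigr)
 =p^{-k}+\beta p^{-m}(1+p^{-s}).
\]
Also $\pi(\cG)\ge\beta(1-p^{-s})$ by \eqref{eq:seed}. Since $s\ge\Delta$,
it follows that
\[
 \sum_{z\in\cG}(\pi(z)-p^{-m})^2\le p^{-k}+3p^{-m-s}\le4p^{-k}.
\]
By Cauchy--Schwarz, the distance of $\pi$ from uniform is
\[
 \sum_z\max\{p^{-m}-\pi(z),0\}\le(1-\beta)+\sqrt{4p^{m-k}}
 \le4p^{-\Delta}+2p^{-\Delta/2}.
\]
This is at most $4p^{-\Delta/2}$ if $p^{-\Delta/2}\le1/2$. Otherwise the
claimed bound is trivial.
\end{proof}

The passage to wiretap protocols is that of \cite{CDS}.

\begin{thm}\label{thm:wiretap}
Let $q$, $n$ and $C$ be as in Theorem~\ref{thm:main}. Let $0\le t<n$ and
$0<\eps<1$, and suppose that $\Delta:=\lceil2\log_q(4/\eps)\rceil$ is at
most $(n-t)/\log^Cn$. Then there is a $(t,\eps,0)$-resilient wiretap
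protocol over $\F_q$ with block length $n$ and message length
$n-t-\Delta$. The same guarantee holds if the intruder adaptively
observes $t$ linear combinations of the transmitted symbols.
\end{thm}

\begin{proof}
Decode with the extractor $f$ of Theorem~\ref{thm:main} for $k=n-t$.
Encode with its inverter, using uniform auxiliary symbols. The encoding
$Y$ of a uniform message is uniform on $\F_q^n$, and the message is
$f(Y)$. Fix the intruder's coins and any possible sequence of queries and
answers. The strings consistent with it form an affine subspace of
dimension at least $n-t$, on which $Y$ is conditionally uniform. Hence
$f(Y)$ is conditionally $\eps$-close to uniform.
\end{proof}

\section{Further Applications and Extensions}\label{sec:further}

\subsection{Arbitrary Alphabets}

For an intruder who reads symbols, the alphabet size need not be a prime
power.

\begin{coro}
Fix an alphabet $\Sigma$ with $|\Sigma|\ge2$. For all large $n$, and all
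integers $t\ge0$ and $1\le\Delta\le(n-t)/\log^Cn$, there is a
$(t,\,4\cdot2^{-\Delta/2}\log|\Sigma|,\,0)$-resilient wiretap protocol
over $\Sigma$ with block length $n$ and message length $n-t-\Delta$.
\end{coro}

\begin{proof}
Identify $\Sigma$ with a product of at most $\log|\Sigma|$ finite fields.
In each component, run the protocol given by Theorem~\ref{thm:main} with
$k=n-t$. The components remain independent after $t$ symbols are
revealed, and their errors add.
\end{proof}

\subsection{Constant Entropy Rate}

The proof of Theorem~\ref{thm:main} uses $\DExt$ only through
\eqref{eq:dir}. Over $\F_2$, Li and Zhong~\cite{LZ24,LZ26} give, for
every constant $\rho>0$, an explicit map with $\Omega(n)$ output bits
whose values at $X$ and $X+v$ are jointly $2^{-\Omega(n)}$-close to
uniform, for all $v\ne0$ and all affine sources $X$ of dimension at least
$\rho n$. Its first $s$ bits satisfy \eqref{eq:dir} as long as $s/n$ is
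below a small constant. So when $q$ is a power of two and $k=\Omega(n)$,
the same proof extends Theorems~\ref{thm:main} and~\ref{thm:wiretap} to
all $\Delta$ up to a small constant times $n$.

\subsection{A Lower Bound on the Entropy Loss}

\begin{prop}\label{prop:lower}
Let $0\le\Delta<k<n$. Every $(k,\eps)$ affine extractor
$f\colon\F_q^n\to\F_q^{k-\Delta}$ has $\eps\ge q^{-\Delta-1}/15$.
\end{prop}

\begin{proof}
We may assume that $\eps\le1/8$. Fix a subspace $A$ of dimension $k+1$,
and put $F_y:=f^{-1}(y)\cap A$. Since $f$ extracts from $A$, every $F_y$
has size at most $5|A|/8$, and at least three quarters of them have size
at least $q^\Delta$. Consider one of the latter, and let $H$ be a uniform
affine hyperplane of $A$. All pairs of distinct points are equally likely
to lie in $H$, so $|F_y\cap H|$ has the hypergeometric variance
\[
 |F_y|\cdot\frac1q\Bigl(1-\frac1q\Bigr)\frac{|A|-|F_y|}{|A|-1}
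 \ge\frac{3|F_y|}{16q}.
\]
The deviation $\bigl||F_y\cap H|-q^\Delta\bigr|$ never exceeds $|F_y|$,
so its mean is at least $3/(16q)$. Summing over $y$, the average error of
$f$ on $H$ is at least
$\frac12q^{-k}\cdot\frac34q^{k-\Delta}\cdot\frac3{16q}
\ge q^{-\Delta-1}/15$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{OW} L.~H. Ozarow and A.~D. Wyner, ``Wire-tap channel II,''
\emph{AT\&T Bell Labs.\ Tech.\ J.}, vol.~63, 1984.

\bibitem{CDS} M.~Cheraghchi, F.~Didier, and A.~Shokrollahi, ``Invertible
extractors and wiretap protocols,'' arXiv:0901.2120.

\bibitem{Bou} J.~Bourgain, ``On the construction of affine extractors,''
\emph{Geom.\ Funct.\ Anal.}, vol.~17, 2007.

\bibitem{Yeh} A.~Yehudayoff, ``Affine extractors over prime fields,''
\emph{Combinatorica}, vol.~31, 2011.

\bibitem{Li11} X.~Li, ``A new approach to affine extractors and
dispersers,'' in \emph{Proc.\ CCC}, 2011.

\bibitem{Li26} X.~Li, ``Asymptotically optimal two source extractors for
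arbitrary constant entropy rate,'' arXiv:2611.32086, 2026.

\bibitem{LZ26} X.~Li and Y.~Zhong, ``Non-malleable affine extractors with
small error and complexity lower bounds,'' arXiv:2610.02407, 2026.

\bibitem{Li16} X.~Li, ``Improved two-source extractors, and affine
extractors for polylogarithmic entropy,'' in \emph{Proc.\ FOCS}, 2016.

\bibitem{Li23} X.~Li, ``Two source extractors for asymptotically optimal
entropy, and (many) more,'' in \emph{Proc.\ FOCS}, 2023.

\bibitem{Rao} A.~Rao, ``Extractors for low-weight affine sources,'' in
\emph{Proc.\ CCC}, 2009.

\bibitem{DF} D.~Doron and O.~Fridman, ``Bit-fixing extractors for
almost-logarithmic entropy,'' in \emph{Proc.\ RANDOM}, 2025.

\bibitem{Feige} U.~Feige, ``Noncryptographic selection protocols,'' in
\emph{Proc.\ FOCS}, 1999.

\bibitem{Li13} X.~Li, ``New independent source extractors with
exponential improvement,'' in \emph{Proc.\ STOC}, 2013.

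\bibitem{CHLLTV} E.~Chattopadhyay, P.~Hatami, C.~H. Lee, S.~Lovett,
A.~Tal, and E.~Viola, ``Exponential correlation bounds for polynomials,''
arXiv:2609.28839, 2026.

\bibitem{GPT} S.~Gryaznov, P.~Pudl\'ak, and N.~Talebanfard, ``Linear
branching programs and directional affine extractors,'' in
\emph{Proc.\ CCC}, 2022.

\bibitem{LZ24} X.~Li and Y.~Zhong, ``Explicit directional affine
extractors and improved hardness for linear branching programs,'' in
\emph{Proc.\ CCC}, 2024.

\bibitem{GR} A.~Gabizon and R.~Raz, ``Deterministic extractors for affine
sources over large fields,'' \emph{Combinatorica}, vol.~28, 2008.

\bibitem{Sha} R.~Shaltiel, ``How to get more mileage from randomness
extractors,'' in \emph{Proc.\ CCC}, 2006.

\bibitem{Shoup} V.~Shoup, ``New algorithms for finding irreducible
polynomials over finite fields,'' \emph{Math.\ Comp.}, vol.~54, 1990.

\bibitem{AGHP} N.~Alon, O.~Goldreich, J.~H{\aa}stad, and R.~Peralta,
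``Simple constructions of almost $k$-wise independent random variables,''
\emph{Random Structures Algorithms}, vol.~3, 1992.

\bibitem{GUV} V.~Guruswami, C.~Umans, and S.~Vadhan, ``Unbalanced
expanders and randomness extractors from Parvaresh--Vardy codes,''
\emph{J.~ACM}, vol.~56, 2009.

\bibitem{Che} M.~Cheraghchi, ``Applications of derandomization theory in
coding,'' Ph.D. thesis, EPFL, arXiv:1107.4709.

\bibitem{NW} N.~Nisan and A.~Wigderson, ``Hardness vs randomness,''
\emph{J.~Comput.\ System Sci.}, vol.~49, 1994.

\bibitem{Tre} L.~Trevisan, ``Extractors and pseudorandom generators,''
\emph{J.~ACM}, vol.~48, 2001.

\bibitem{Jus} J.~Justesen, ``A class of constructive asymptotically good
algebraic codes,'' \emph{IEEE Trans.\ Inf.\ Theory}, vol.~18, 1972.

\bibitem{Raz} A.~A. Razborov, ``Lower bounds on the size of bounded depth
circuits over a complete basis with logical addition,''
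\emph{Math.\ Notes}, vol.~41, 1987.

\bibitem{Smo} R.~Smolensky, ``Algebraic methods in the theory of lower
bounds for Boolean circuit complexity,'' in \emph{Proc.\ STOC}, 1987.

\bibitem{ILL} R.~Impagliazzo, L.~Levin, and M.~Luby, ``Pseudo-random
generation from one-way functions,'' in \emph{Proc.\ STOC}, 1989.

\bibitem{FKN} E.~Friedgut, G.~Kalai, and A.~Naor, ``Boolean functions
whose Fourier transform is concentrated on the first two levels,''
\emph{Adv.\ Appl.\ Math.}, vol.~29, 2002.

\end{thebibliography}

\appendices

\section{Proof of Lemma~\ref{lem:rigid}}\label{app:rigid}

All implied constants in this appendix are absolute. Norms are $L_2$
norms under the uniform measure on $\Omega^m$. A real function $f$ on
$\Omega^m$ has the orthogonal (Efron--Stein) decomposition
$f=\sum_{S\subseteq[m]}f_S$, where $f_S$ depends only on the coordinates
in $S$ and has mean zero in each of them. Write
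$f^{\ge2}:=\sum_{|S|\ge2}f_S$. We begin with a weak form of the theorem
of Friedgut, Kalai and Naor~\cite{FKN} for product spaces.

\begin{prop}\label{prop:fkn}
Let $f\colon\Omega^m\to\zo$ satisfy $\|f^{\ge2}\|^2\le\tau$ and
$s:=\sum_i\|f_{\{i\}}\|^2>0$. Then $f$ differs from a Boolean function of
one coordinate with probability $O(\tau/s)$.
\end{prop}

\begin{proof}
Split the coordinates into two sets. Write $f=\mu+A+B+g$, where
$\mu=\Exp f$, $g=f^{\ge2}$, and $A,B$ are the sums of the $f_{\{i\}}$
over the two sets. Then $A$ and $B$ are independent with mean zero, so
\[
 \Exp[fAB]=\Exp[gAB],\qquad \Exp[(f-g)^2AB]=2\|A\|^2\|B\|^2 .
\]
Both $\mu+A$ and $\mu+B$ are conditional expectations of $f$, so
$|f-g|\le2$. Since $f=f^2$, this gives $|f-(f-g)^2|\le3|g|$. Hence
$2\|A\|^2\|B\|^2\le4\Exp|gAB|\le4\|g\|\|A\|\|B\|$, and so
$\|A\|^2\|B\|^2\le4\tau$.

Put $s_i:=\|f_{\{i\}}\|^2$. Averaging over a uniformly random split gives
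\[
 s\,(s-\max_is_i)\le\sum_{i\ne i'}s_is_{i'}\le16\tau .
\]
So $\|f-\mu-f_{\{i\}}\|^2\le\tau+16\tau/s$ for some $i$. Rounding
$\mu+f_{\{i\}}$ to the nearer of $0$ and $1$ gives a function that
differs from $f$ with probability at most four times this quantity.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rigid}]
We may assume that $C_0W^4\eta^{1/4}\le1$. Put $\xi:=2W\sqrt\eta$ and
$\tau:=\sqrt\xi$. Since $K\le W$, we have $K^3\tau\le2/C_0$, which we may
take to be as small a constant as we wish.

\emph{Step 1: extending $F$.} For $a\in\Omega^m$, let $\bar a$ be a
nearest point of $\cB$ in Hamming distance, and set $F(a):=F(\bar a)$.
The distance to $\cB$ is $1$-Lipschitz and vanishes with probability at
least $\exp(-\eta m)$. By the bounded differences inequality, its mean is
at most $m\sqrt{\eta/2}$. Changing one coordinate changes $\kappa$ by at
most $W$. So for every random pair $(a,b)$ with uniform marginals,
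\begin{equation}\label{eq:test}
 |\Exp\,\kappa(a,b)-\Exp\,\kappa'(F(a),F(b))|
 \le(\eta+2W\sqrt{\eta/2})m\le\xi m .
\end{equation}
For $e=(i,\alpha)\in[m]\times\Omega$, write $w_e:=w_i(\alpha)$,
$w'_e:=w'_i(\alpha)$, $\delta_e(a):=\one[a_i=\alpha]$ and
$f_e(a):=\one[F(a)_i=\alpha]$. Then
\[
 \kappa(a,b)=\sum_ew_e\delta_e(a)\delta_e(b),\qquad
 \kappa'(F(a),F(b))=\sum_ew'_ef_e(a)f_e(b).
\]

\emph{Step 2: most coordinates of $F$ copy one input coordinate.} Let $a$
be uniform. Obtain $b$ by keeping each coordinate with probability $\rho$
and resampling it otherwise. Then
$N_\rho(f):=\Exp f(a)f(b)=\sum_S\rho^{|S|}\|f_S\|^2$. Put
$\mu_e:=\Exp f_e$. With $\rho=1$ and $\rho=0$, \eqref{eq:test} says that
$\sum_ew'_e\mu_e$ and $\sum_ew'_e\mu_e^2$ are within $\xi m$ of $mW/K$
and $mW/K^2$, respectively. As $\sum_ew'_e=mW$, this gives
\[
 \sum_ew'_e(\mu_e-1/K)^2\le2\xi m .
\]
The quantity $N_1(f)-2N_{1/2}(f)+N_0(f)$ vanishes for $f=\delta_e$ and is
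always at least $\|f^{\ge2}\|^2/2$. So \eqref{eq:test} also gives
\[
 \sum_ew'_e\|f_e^{\ge2}\|^2\le8\xi m .
\]

Call $i'$ \emph{regular} if $(\mu_e-1/K)^2+\|f_e^{\ge2}\|^2\le\tau$ for
all $e\in\{i'\}\times\Omega$. All weights are at least one, so at most
$10\tau m$ indices are not regular. Let $e$ belong to a regular index.
Proposition~\ref{prop:fkn} applies to $f_e$ with
$s\ge\mu_e(1-\mu_e)-\tau\ge1/(4K)$. It gives a Boolean function of one
coordinate that differs from $f_e$ with probability $O(K\tau)$. The mean
of this function is a multiple of $1/K$ within $\sqrt\tau+O(K\tau)<1/K$
of $1/K$. It therefore equals $1/K$, and the function is
$\delta_{\pi(e)}$ for some $\pi(e)\in[m]\times\Omega$.

If $e\ne e'$ belong to the same regular index, then $f_ef_{e'}=0$. Hence
$\Exp\,\delta_{\pi(e)}\delta_{\pi(e')}=O(K\tau)<1/K^2$. This forces
$\pi(e)$ and $\pi(e')$ to name different symbols of the same coordinate.
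So $\pi$ maps $\{i'\}\times\Omega$ bijectively onto $\{i\}\times\Omega$
for some $i$. We say that $i'$ \emph{copies} $i$.

\emph{Step 3: comparing the weights.} Let $\tilde w_i(\alpha)$ be the sum
of $w'_e$ over all $e$ with $\pi(e)=(i,\alpha)$. Let $I$ be the set of
indices $i$ for which $w_i(\alpha_i)>\tilde w_i(\alpha_i)$ for some
symbol $\alpha_i$. For $i\in I$, choose a permutation of $\Omega$ whose
only fixed point is $\alpha_i$. For $i\notin I$, choose one with no fixed
point. Both exist because $K\ge3$. Let $a$ be uniform, and obtain $b$ by
applying these permutations to its coordinates. Then
\begin{align*}
 \Exp\,\kappa(a,b)&=\frac1K\sum_{i\in I}w_i(\alpha_i),\\
 \Exp\,\kappa'(F(a),F(b))&\le\frac1K\sum_{i\in I}\tilde w_i(\alpha_i)
   +O(WK\tau m).
\end{align*}
The error term accounts for the irregular indices and for replacing each
remaining $f_e$ by $\delta_{\pi(e)}$. The weights are integers, so
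\eqref{eq:test} gives
$|I|\le K\xi m+O(WK^2\tau m)=O(W^4\eta^{1/4}m)$.

Every $i\notin I$ satisfies $\tilde w_i\ge w_i>0$ and is therefore copied
at least once. There are at most $m$ copies in all, so at most $|I|$ of
these indices are copied more than once. Suppose that $i\notin I$ is
copied by exactly one $i'$. Then $\tilde w_i$ is a permutation of
$w'_{i'}$. It dominates $w_i$ and has the same sum, so it equals $w_i$.
Thus at most $2|I|$ indices fail the conclusion of the lemma.
\end{proof}

\section{Proof of Lemma~\ref{lem:corr}}\label{app:corr}

The number of points at which a function is nonzero equals the rank of
multiplication by that function. We bound this rank from below by passing
to leading terms. The argument is a dimension count in the tradition of
\cite{Smo}, and we claim no priority over \cite{CHLLTV} for it.

\emph{One block.} Put $D:=d+1$ and $h:=(p-1)\lambda/2$. Let $|x|$ denote
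the integer sum of the coordinates of $x\in\F^\lambda$. Let $\cP_w$ be
the space of functions $\F^\lambda\to\F$ of degree at most $w$, with
$\cP_w=0$ for $w<0$. The functions $\prod_i\binom{x_i}{a_i}$ with
$a\in\{0,\dots,p-1\}^\lambda$ and $|a|\le w$ form a basis of $\cP_w$.
Their evaluation matrix on $\{|x|\le w\}$ is unitriangular. So no nonzero
member of $\cP_w$ vanishes on that set. By the symmetry
$x_i\mapsto p-1-x_i$, none vanishes on $\{|x|\ge2h-w\}$ either.
Consequently,
\begin{equation}\label{eq:direct}
 f,g\in\cP_{h-1}\ \text{ and }\ f+\Maj\cdot g=0
 \quad\Longrightarrow\quad f=g=0 .
\end{equation}
Moreover, $p^{-\lambda}\dim\cP_{h-D-1}$ is the probability that
$|x|\le h-D-1$. By the Berry--Esseen theorem, it is at least $1/4$ when
$\lambda$ is a sufficiently large even constant times $D^2$. Fix such a
$\lambda$.

Define an increasing sequence of spaces by
$\cF_w:=\cP_w+\Maj\cdot\cP_{w-D}$ for $w<h$, and let $\cF_w$ consist of
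all functions for $w\ge h$. Multiplication by a coordinate maps $\cF_w$
into $\cF_{w+1}$. Since $\Maj^2=\Maj$, multiplication by $\Maj$ maps
$\cF_w$ into $\cF_{w+D}$. It thus induces an operator $\partial_0$ on
$\mathcal A:=\bigoplus_w\cF_w/\cF_{w-1}$ that raises the index by $D$. We
have $\partial_0^2=0$, because $\Maj^2=\Maj$ raises the index by less
than $2D$. By \eqref{eq:direct}, $\partial_0$ is injective on
$\cP_w/\cP_{w-1}$ whenever $w+D<h$. Hence
$\rk\,\partial_0\ge\dim\cP_{h-D-1}\ge p^\lambda/4$.

\emph{Many blocks.} In each block choose a basis adapted to the spaces
$\cF_w$. Give each product of basis functions the sum of their indices.
This filters the functions on $(\F^\lambda)^b$, with graded space
$\mathcal A^{\otimes b}$. Let $\partial_i$ act as $\partial_0$ on the
$i$th factor, and put $F:=\sum_ic_i\Maj(x_i)+Q$. Multiplication by $Q$
raises the index by at most $d<D$. So multiplication by $F$ raises it by
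at most $D$, with leading part $\partial:=\sum_ic_i\partial_i$.

For $a\in\F$, multiplication by $\one[F=a]=1-(F-a)^{p-1}$ therefore
raises the index by at most $(p-1)D$, with leading part
$-\partial^{p-1}$. Its matrix is block triangular, with the leading part
on the diagonal. So its rank is at least that of the leading part:
\begin{equation}\label{eq:rank}
 |F^{-1}(a)|\ge\rk\,\partial^{p-1}.
\end{equation}

\emph{Jordan blocks.} The $\partial_i$ commute and have square zero, so
every linear combination of them has $p$th power zero. For an operator
with $p$th power zero, call the fraction of the dimension that lies in
Jordan blocks of size less than $p$ its \emph{defect}.

On a group of $p-1$ factors we have
$(\sum_ic_i\partial_i)^{p-1}=(p-1)!\prod_ic_i\partial_i$. The rank of
this operator is at least a $4^{-(p-1)}$ fraction of the dimension. So
the defect on the group is at most $1-4^{-p}$.

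Next, let $A$ be a single Jordan block of size $p$ with cyclic vector
$e$, and let $B$ act on a space $U$ with $B^p=0$. For $z\in U$, the
vector $(A\otimes1+1\otimes B)^{p-1}(e\otimes z)$ has component $z$ along
$A^{p-1}e$. So this power has rank at least $\dim U$, and all Jordan
blocks of $A\otimes1+1\otimes B$ have size $p$. It follows that the
defect on a tensor product is at most the product of the defects. Thus
$\partial$ has defect at most
$\zeta:=(1-4^{-p})^{\lfloor b/(p-1)\rfloor}$.

Each Jordan block of size $p$ contributes one to $\rk\,\partial^{p-1}$.
By \eqref{eq:rank}, $F$ takes every value with probability at least
$(1-\zeta)/p$. Hence $|\Exp\,\omega^F|\le\zeta$. \qed

\end{document}
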